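\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\Gamma}
\newcommand{\Ld}{\Lambda}
\newcommand{\og}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ml}{\mathcal}
\newcommand{\tnu}{\tilde{\nu}}
\newcommand{\hnu}{\hat{\nu}}
\newcommand{\PTM}{\mathbb{P}TM}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\loc}{\mathrm{loc}}

\title{Stationary measures and orbit closures of real-analytic random dynamical systems on surfaces}
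\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chung classified the stationary measures and orbit closures of an area-preserving random walk on a closed surface, assuming that the walk is uniformly expanding. We prove that for real-analytic maps this assumption follows from a qualitative condition on the group they generate. If the group preserves no probability measure on the projectivized tangent bundle and no finite union of analytic circles, then every finitely supported measure that generates it as a group is uniformly expanding. The measure need not be symmetric, and the semigroup it generates need not contain any inverses. The condition is necessary for symmetric measures, and the theorem is false for $C^\infty$ maps. The proof rests on a structure theorem for stationary measures with non-random stable direction. As applications we treat discrete perturbations of standard maps with an arbitrary real-analytic kick, and the $\Out(F_2)$-action on every smooth relative $\mathrm{SU}(2)$-character variety.
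\end{abstract}

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on $\mathrm{SL}(2,\R)$. Furstenberg \cite{F} showed that if the group generated by the support of $\mu$ preserves no probability measure on the projective line, then random products expand every nonzero vector exponentially. This hypothesis does not involve the weights of $\mu$, nor the semigroup that $\mu$ generates. When the matrices have integer entries, the walk on $\T^2$ is moreover rigid: orbits are finite or dense, and ergodic stationary measures are finitely supported or Lebesgue \cite{BFLM, BQ}.

Building on the work of Brown and Rodriguez Hertz \cite{BR}, Chung \cite{C} proved the same rigidity for area-preserving diffeomorphisms of a closed surface, under a quantitative hypothesis on $\mu$ called \emph{uniform expansion}. He checked it by hand for certain perturbations of the standard map with large coupling, and by computer on one character variety. Later work has drawn stronger conclusions from hypotheses of this kind: exponential mixing \cite{DD}, equidistribution without Ces\`aro averages \cite{BZ}, and rigidity in higher dimensions \cite{BEFR, BZ}.

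Uniform expansion can fail for two reasons. There may be an invariant measure on the projectivized tangent bundle, as in the linear case. There may also be a stationary measure which is not invariant, and whose stable direction does not depend on the random word. The second possibility is the one left open by the trichotomy of \cite{BR}. It has been excluded in several algebraic settings, by Cantat and Dujardin for projective surfaces \cite{CD1, CD2}, by Cantat, Dupont and Martin-Baillon for Markov surfaces \cite{CDM}, and by Nerri\`ere for polynomial automorphisms of the plane \cite{N}. These arguments tell stable manifolds apart through their global complex geometry, which is not available for a general real-analytic map.

The main result of this paper, Theorem C below, removes the hypothesis of uniform expansion from Chung's theorem for all real-analytic maps. It is replaced by Furstenberg's condition together with the absence of invariant circles. We begin with what this gives in the two concrete settings of \cite{C}.

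\subsection{Main results}

Throughout, $M$ is a closed connected real-analytic surface with a Riemannian metric, and $m$ is a probability measure on $M$ with smooth positive density. We write $\PTM$ for the bundle of tangent lines, and $\mu^{(n)}$ for the $n$-th convolution power of $\mu$.

\begin{definition}
A finitely supported probability measure $\mu$ on the diffeomorphisms of $M$ is \emph{uniformly expanding} if there are $C>0$ and $N\in\N$ such that
$$ \int \log\|D_zf(v)\|\,d\mu^{(N)}(f)>C \qquad\text{for every unit tangent vector } (z,v). $$
\end{definition}

If $\mu$ is uniformly expanding and its support consists of $m$-preserving $C^2$ maps, then by \cite[Thm.~C, Prop.~4.1, Prop.~4.2]{C} the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item Every ergodic $\mu$-stationary measure has a positive Lyapunov exponent, and is finitely supported or equal to $m$.
\item Every orbit of the \emph{semigroup} generated by the support of $\mu$ is finite or dense. If the orbit of $z$ is infinite, then $\frac1n\sum_{k=1}^n\mu^{(k)}*\delta_z\to m$.
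\end{enumerate}

\begin{theoremA}
Let $V:\R\to\R$ be real-analytic with $V(x+2\pi)-V(x)\in2\pi\Z$. On $\T^2=(\R/2\pi\Z)^2$ let
$$ F(x,y)=(V(x)-y,\,x),\qquad F_b(x,y)=F(x+b,\,y). $$
Let $\Omega\subset\R/2\pi\Z$ be finite, and let $H$ be the group generated by the differences of its elements. Assume that $V'$ is non-constant on every coset of $H$. Then every probability measure with support $\{F_b:b\in\Omega\}$ is uniformly expanding, so (R1) and (R2) hold.

For the standard map, $V(x)=L\sin x+2x$ with $L\neq0$, the assumption holds whenever $|H|\geq3$. If in addition $|H|\notin\{3,4,6\}$, then every orbit is dense and Lebesgue measure is the only stationary measure.
\end{theoremA}

If $H$ is infinite, the assumption only says that $V$ is not affine. In \cite[Thm.~A]{C} one has $\Omega=\{k\ep:|k|\le r\}$, with $L$ and $r$ large and $L^{-1+\delta}\le\ep<1/(2r+1)$. Theorem A allows every $L\ne0$, every $r\ge1$ and every $\ep\in(0,\pi)$, and it excludes finite orbits when $\ep<\pi/3$. For noise with a density, see \cite{BXY, LS}.

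\begin{theoremB}
Let $s\in(-2,2)$, and let $\mathfrak X_s$ be the relative $\mathrm{SU}(2)$-character variety of $F_2$ with commutator trace $s$, equipped with its natural measure. Let $\mu$ be a finitely supported probability measure whose support generates a subgroup of finite index in $\Out(F_2)$. Then $\mu$ is uniformly expanding on $\mathfrak X_s$, so (R1) and (R2) hold.
\end{theoremB}

This contains \cite[Thm.~B]{C}, which concerns $s=1.99$ and one set of sixteen generators. The closest earlier result is that of \cite{CDM}, where the stationary measures on Markov surfaces are classified, by algebraic methods, for measures generating the mapping class group.

\subsection{Uniform expansion}

We say that $\mu$ \emph{generates} $\G$ if $\G$ is the smallest \emph{group} containing the support of $\mu$. An \emph{analytic circle} is the image of a real-analytic immersion of the circle into $M$.

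\begin{theoremC}
Let $\G$ be a finitely generated group of real-analytic diffeomorphisms of $M$ preserving $m$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every finitely supported probability measure that generates $\G$ is uniformly expanding.
\item Some symmetric finitely supported probability measure that generates $\G$ is uniformly expanding.
\item $\G$ preserves no probability measure on $\PTM$, and no non-empty finite union of analytic circles.
\end{enumerate}
In particular, under (iii), every finitely supported $\mu$ that generates $\G$ satisfies (R1) and (R2).
\end{theoremC}

Under (iii), both $\mu$ and its image under $f\mapsto f^{-1}$ are uniformly expanding. This is the hypothesis of \cite[Thm.~1.1, Case I]{BZ}, so the Ces\`aro average in (R2) can then be dropped.

Analyticity is needed. In Proposition \ref{smooth} we give two $C^\infty$ maps whose group satisfies (iii), while their semigroup has an orbit that is neither finite nor dense.

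Theorem C is deduced from the following structure theorem, whose first part does not require an invariant area. A \emph{maximal curve} is a regular real-analytic curve continued as far as possible (see Section \ref{curves}). It is an immersed line or an immersed circle.

\begin{theoremD}
Let $\mu$ be a finitely supported probability measure on the real-analytic diffeomorphisms of $M$, generating a group $\G$. Let $\nu$ be an ergodic $\mu$-stationary measure with one positive and one negative exponent, whose stable direction is non-random. Assume that $\nu$ is not $\G$-invariant. Then there is a $\G$-invariant family $\ml L$ of maximal curves such that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\ml L$ is finite and its union has full $\nu$-measure.
\item The members of $\ml L$ are pairwise disjoint, injectively immersed lines, and almost every global stable manifold is a member of $\ml L$.
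\end{enumerate}
If $\mu$ is symmetric and $\G$ preserves $m$, then (a) holds and the members of $\ml L$ are circles.
\end{theoremD}

For $\mu$ not symmetric, lines do occur. An example is the pair $z\mapsto Az$, $z\mapsto Az+b$ on $\T^2$, where $A$ is hyperbolic and $b\neq0$ lies on the stable line through the origin.

We do not classify the invariant measures on $\PTM$ in general. In particular, we do not decide when (iii) holds for subgroups of infinite index in $\Out(F_2)$.

\subsection{Outline of the proof}

The main difficulty is that a stationary measure only sees the semigroup, while (iii) concerns the group. We first show that a non-random stable direction forces the germs of the stable manifolds to be non-random. This step adapts an argument of Cantat and Dujardin \cite[Sect.~9]{CD1}, which relies on a lemma of Bedford, Lyubich and Smillie on complex tangencies \cite[Lem.~6.4]{BLS}. We then continue these germs analytically. Unless $\nu$ lives on finitely many curves, the stable manifolds turn out to be complete, so that their continuations cannot cross. An entropy argument shows that inverses of the generators also send typical curves to typical curves. The whole group therefore preserves a family of curves without crossings, and we show that this is incompatible with uniform expansion of a \emph{symmetric} walk on $\G$.

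The paper is organized as follows.
\begin{itemize}
\item Section \ref{prelim} collects the facts we need about analytic curves and stable manifolds.
\item Section \ref{nonrandom} proves Theorem D.
\item Section \ref{criterion} proves Theorem C.
\item Section \ref{smap} proves Theorem A and gives the $C^\infty$ counterexample.
\item Section \ref{cvariety} proves Theorem B.
\end{itemize}

\section{Analytic curves and stable manifolds}\label{prelim}

\subsection{Maximal curves}\label{curves}

Consider the set of all germs of one-dimensional real-analytic submanifolds of $M$. With the topology of analytic continuation it is a one-dimensional manifold immersed in $M$, and it is Hausdorff by the identity theorem. A \emph{maximal curve} is one of its connected components. With the induced metric, a maximal curve is isometric to an open interval, possibly unbounded, or to a circle. We call it a \emph{line} or a \emph{circle} accordingly, and we often identify it with its image in $M$.

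Analytic diffeomorphisms permute the maximal curves. Two distinct germs at a point meet only at that point. Hence two distinct maximal curves have countable intersection, and each has countably many self-intersections.

\subsection{Classical facts about stable manifolds}

Let $\mu$ have finite support $\ml S$ consisting of real-analytic diffeomorphisms. Let $\nu$ be an ergodic stationary measure with one positive and one negative exponent. On $X=\ml S^\Z\times M$ define $T(\og,z)=(\sigma\og,\og_0(z))$, where $\sigma$ is the shift. For $x=(\og,z)$ and $n\ge0$ write
$$ f^n_\og=\og_{n-1}\circ\cdots\circ\og_0,\qquad z_n=f^n_\og(z). $$
We call $(\og_n)_{n\geq0}$ the \emph{future} of $x$, and $(\og_n)_{n<0}$ its \emph{past}.

Let $\tnu$ be the natural extension of $\mu^\N\times\nu$. It is an ergodic $T$-invariant measure, under which $\og$ has law $\mu^\Z$, the point $z$ has law $\nu$, and the future is independent of the pair (past, $z$). The stable direction $E^s(x)$ depends only on the future and on $z$. It is \emph{non-random} if it is almost everywhere a function $E(z)$ of $z$ alone. In that case $Df(E(z))=E(fz)$ for $f\in\ml S$ and $\nu$-a.e.\ $z$.

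The following facts from Pesin theory hold on an invariant set of full $\tnu$-measure. Their proofs take place in Lyapunov charts along one orbit, and apply unchanged to random compositions (see \cite{LQ}).

\begin{enumerate}[label=(P\arabic*)]
\item \emph{Stable manifolds} \cite[Ch.~III]{LQ}. The set $W^s(x)$ of points $y$ for which $d(f^n_\og y,z_n)\to0$ exponentially is an injectively immersed line, tangent to $E^s(x)$ at $z$. Its tangent vectors are exponentially contracted by $Df^n_\og$. If $y\in W^s(x)$, then $f^n_\og y$ lies on the local stable curve $W^s_\loc(T^nx)$ for all large $n$. Reversing time gives $W^u(x)$ and $E^u(x)$.

\item \emph{Complex discs} (compare \cite[Sect.~7]{CD1}). The maps in $\ml S$ extend holomorphically to a neighborhood of $M$ in its complexification. Running the graph transform in complexified charts shows that $W^s_\loc(x)$ is the real part of a holomorphic disc $D(x)$. In particular $W^s(x)$ is analytic. If $x$ and $x'$ have the same future, then $D(x)$ and $D(x')$ coincide near any common point. Indeed, if they meet, then for large $n$ both of their images lie in $D(T^nx)$.

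\item \emph{Ma\~n\'e partition} (\cite{M}, \cite[Sect.~2.4]{LY}). There is a countable partition $Q$ of $X$ with finite entropy and the following property. Put $Q_n(x)=Q(T^nx)$. If $x=(\og,z)$ and $x'=(\og',z')$ have the same future and $Q_n(x)=Q_n(x')$ for all $n\geq0$, then $z'\in W^s(x)$.

\item \emph{Boxes} \cite[Sect.~S.4]{KM}. There are sets $\Ld=\Ld_1\sqcup\dots\sqcup\Ld_J\subset X$ of measure arbitrarily close to $1$, with $\tnu(\Ld_j)>0$, and embedded squares $R_1,\dots,R_J\subset M$, as follows. An \emph{s-curve} of $R_j$ is a nearly horizontal $C^1$ graph joining its left and right sides, and a \emph{u-curve} is a nearly vertical one joining its top and bottom. Each s-curve crosses each u-curve exactly once, transversally. An \emph{s-strip} or \emph{u-strip} is the region between two disjoint such curves. For $x\in\Ld_j$, the point $z$ is interior to $R_j$ and lies on an s-curve $\alpha(x)\subset W^s(x)$ and on a u-curve $\beta(x)\subset W^u(x)$.

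If $x\in\Ld_i$, $T^nx\in\Ld_j$ and $n$ is large, there is an s-strip $C\ni z$ of $R_i$, exponentially close to $\alpha(x)$, such that $f^n_\og C$ is a u-strip of $R_j$. Every s-curve of $R_j$ meets $f^n_\og C$ in the image of an s-curve of $R_i$. Every u-curve of $R_i$ meets $C$ in an arc whose image is a u-curve of $R_j$, exponentially $C^1$-close to $\beta(T^nx)$.

\item \emph{Inclination lemma} (a consequence of the same graph transform). If a $C^1$ arc crosses $W^s(x)$ transversally, then for every large $n$ with $T^nx\in\Ld_j$, its image under $f^n_\og$ contains a u-curve of $R_j$.
\end{enumerate}

\section{Non-random stable directions}\label{nonrandom}

In this section $\mu$ and $\nu$ are as in Section \ref{prelim}. Stationarity gives $f_*\nu\ll\nu$ for every $f\in\ml S$.

\subsection{Sets saturated by stable manifolds}

The first lemma is a form of the invariance principle. Its proof is the classical computation of Rokhlin and Sinai \cite{RS} for the Pinsker algebra.

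\begin{lemma}\label{saturated}
Let $A\subset M$ be $\nu$-measurable. Suppose there is a set $G\subset X$ of full measure such that $1_A(z)=1_A(z')$ whenever $x=(\og,z)$ and $x'=(\og',z')$ belong to $G$, have the same future, and satisfy $z'\in W^s(x)$. Then $f_*\nu(A)=\nu(A)$ for all $f\in\ml S$.
\end{lemma}

\begin{proof}
Let $Q$ be as in (P3), and fix $k\ge1$. Suppose that two typical points of $X$ share $\og_{\ge1}$ and $Q_{\ge k}$. Their positions at time $k$ lie on one stable manifold, hence so do their positions at time $1$. Thus $1_A(z_1)$ is almost everywhere a function of $(\og_{\geq1},Q_{\ge k})$. Since $\og_0$ is independent of $\og_{\geq 1}$, the mutual information satisfies
\begin{equation}\label{info}
I(\og_0;1_A(z_1))\le I(\og_0;Q_{\geq k}\mid\og_{\geq1}).
\end{equation}
The process $(\og_n,Q_n)$ is stationary, so for $n\geq k$,
\begin{align*}
I(\og_0;Q_{[k,n]}\mid\og_{\ge1})
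&=H(Q_{[k-1,n-1]}\mid\og_{\ge0})-H(Q_{[k,n]}\mid\og_{\ge0})\\
&=H(Q_{k-1}\mid Q_{[k,n]},\og_{\ge0})-H(Q_n\mid Q_{[k-1,n-1]},\og_{\ge0}).
\end{align*}
Let $h=\lim\frac1nH(Q_{[1,n]}\mid\og)$, where we condition on the whole two-sided word. Applying the chain rule in the two possible orders gives
$$ h=H(Q_0\mid Q_{<0},\og)=H(Q_0\mid Q_{>0},\og). $$
In particular $H(Q_n\mid Q_{[k-1,n-1]},\og_{\ge0})\ge h$. Letting $n\to\infty$, we find that the right side of \eqref{info} is at most
$$ H(Q_0\mid Q_{>0},\og_{\geq1-k})-h, $$
which tends to $0$ as $k\to\infty$. Hence $1_A(z_1)$ is independent of $\og_0$. The lemma follows, because $z_1$ has law $\nu$, and has conditional law $f_*\nu$ given $\og_0=f$.
\end{proof}

\subsection{Tangencies}

\begin{lemma}\label{tangency}
Assume that the stable direction is non-random. Assume also that for $\nu$-a.e.\ $z$, two independent futures almost surely give distinct germs of stable manifolds at $z$. Then $\nu$ is $\G$-invariant.
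\end{lemma}

\begin{proof}
For $\eta\in\ml S^\N$, let $x[\eta]$ be the point obtained from $x$ by replacing its future with $\eta$. If $(x,\eta)$ has law $\tnu\times\mu^\N$, then $x[\eta]$ has law $\tnu$.

For typical $(x,\eta)$, choose holomorphic coordinates $(t,w)$ centered at $z$ in which $D(x)$ is the axis $w=0$. Near $z$ the disc $D(x[\eta])$ is then a graph $w=\varphi(t)$, with $\varphi(0)=\varphi'(0)=0$ and $\varphi\not\equiv0$.

Choose a set $\ml G$ of typical pairs $(x,\eta)$, of measure greater than $0.99$, on which the sizes and curvatures of both discs and the distortion of the coordinates are uniformly controlled. There is then $r>0$ with the following property. Suppose that $(x,\eta),(x',\eta)\in\ml G$, that $x$ and $x'$ have the same future, and that $z'=(t_0,0)\in W^s_\loc(x)$ with $|t_0|<r/2$. Then $D(x[\eta])$ and $D(x'[\eta])$ contain the graphs of holomorphic functions $\varphi$ and $\psi$ on $\{|t|<r\}$, bounded by $1/4$. Since $E^s(x'[\eta])=E^s(x')$ is tangent to the axis, we have
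$$ \psi(t_0)=\psi'(t_0)=0. $$

As $t\to0$, the ratio $|\varphi'/\varphi|$ has order $1/|t|$, while $\log(1/|\varphi|)$ has order $\log(1/|t|)$. After removing a small part of $\ml G$, we may therefore fix $r'\in(0,r/2)$ such that, on $\ml G$,
\begin{equation}\label{logder}
\varphi(t)\neq0\quad\text{and}\quad\left|\frac{\varphi'(t)}{\varphi(t)}\right|>\frac4r\log\frac1{|\varphi(t)|}\qquad\text{for }0<|t|<r'.
\end{equation}

We claim that $|t_0|<r'$ implies $t_0=0$. Suppose that $0<|t_0|<r'$, and put $g=\varphi-\psi$. Then $g(t_0)=\varphi(t_0)\neq0$ and $g'(t_0)=\varphi'(t_0)$. The points $x[\eta]$ and $x'[\eta]$ have the same future, so by (P2) the function $g$ vanishes either identically or nowhere. It therefore vanishes nowhere, and $\log(1/|g|)$ is positive and harmonic on the disc of radius $r/2$ about $t_0$. Harnack's gradient estimate gives
$$ \left|\frac{g'(t_0)}{g(t_0)}\right|\le\frac4r\log\frac1{|g(t_0)|}, $$
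which contradicts \eqref{logder}. This proves the claim.

Let $G_0$ be the set of $x$ with $\mu^\N\{\eta:(x,\eta)\in\ml G\}>1/2$. Then $\tnu(G_0)>1/2$, and any two points of $G_0$ admit a common $\eta$. Let $G$ be the set of typical points that visit $G_0$ with frequency $\tnu(G_0)$.

Suppose that $x,x'\in G$ have the same future and that $z'\in W^s(x)$. There are arbitrarily large $n$ for which both $T^nx$ and $T^nx'$ lie in $G_0$. For such $n$ large, $z_n'$ lies on $W^s_\loc(T^nx)$ and is as close to $z_n$ as we wish. The claim gives $z_n'=z_n$, so $z'=z$. Lemma \ref{saturated} now applies to every Borel set, and so $f_*\nu=\nu$ for all $f\in\ml S$.
\end{proof}

\begin{proposition}\label{germs}
Under the assumptions of Theorem D, the germ of $W^s(x)$ at $z$ is almost everywhere a function of $z$ alone.
\end{proposition}

\begin{proof}
Let $\kappa_z$ be the law of this germ given $z$, and let $a(z)$ be the largest mass of an atom of $\kappa_z$. For every germ $W$ at $z$,
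\begin{equation}\label{kappa}
\kappa_z(W)=\sum_{f\in\ml S}\mu(f)\,\kappa_{fz}(fW).
\end{equation}
So $a(z)\le\sum_f\mu(f)a(fz)$. Since $\nu$ is stationary and ergodic, $a$ is almost everywhere constant. By Lemma \ref{tangency}, $a>0$.

Fix a typical $z$ and a germ $W$ with $\kappa_z(W)=a$. By \eqref{kappa} and induction, $\kappa_{z_n}(f^n_\og W)=a$ for every word and every $n$. This number is the conditional probability, given $\og_0,\dots,\og_{n-1}$, that the germ of the stable manifold at $z$ is $W$. L\'evy's zero-one law gives $a=1$.
\end{proof}

We write $\ell(z)$ for the maximal curve through this germ. For $f\in\ml S$ and $\nu$-a.e.\ $z$ we have $\ell(fz)=f\ell(z)$.

\subsection{Completeness of the stable manifolds}

The next proof uses strips in the manner of Katok's construction of horseshoes \cite{KM}. It does not require positive entropy.

\begin{lemma}\label{complete}
Suppose that $\nu$ gives zero mass to every maximal curve. Then for almost every $x$, both components of the line $W^s(x)$ with $z$ removed have infinite length. In particular $W^s(x)$ is a maximal curve.
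\end{lemma}

\begin{proof}
The event that one of the two components has finite length is $T$-invariant. Suppose that it has full measure. We can then choose $\Ld$ as in (P4), with $\tnu(\Ld)>1/2$, and $B<\infty$, such that one component has length at most $B$ for every $x\in\Ld$. Let $\delta>0$ be a lower bound for the lengths of all s-curves. Fix an integer $p>B/\delta$ and put $k=2p+1$.

Given the future, $z$ has law $\nu$, which charges no stable manifold. Hence there are $2Jk$ points of $\Ld$ which have a common future, lie on pairwise distinct stable manifolds, and each visit $\Ld$ with frequency greater than $1/2$. For infinitely many $n$, at least half of them are in $\Ld$ at time $n$, so at least $k$ of them are in one $\Ld_j$. Passing to a subsequence, we obtain points $x^1,\dots,x^k\in\Ld$ and an index $j$ such that $T^nx^i\in\Ld_j$ for all $i$, for arbitrarily large $n$.

Let $C_1,\dots,C_k$ be the s-strips given by (P4) for such an $n$. The compact curves $\alpha(x^i)$ are pairwise disjoint, so the $C_i$ are pairwise disjoint when $n$ is large. As the future is common, the images $f^n_\og C_i$ are pairwise disjoint u-strips of $R_j$. Relabel so that they appear from left to right, and let $x=x^{p+1}$ correspond to the middle one.

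The s-curve $\alpha(T^nx)$ crosses all $k$ strips in order, and $z_n$ lies in the middle strip. Each crossing pulls back to an s-curve contained in $W^s(x)$. So $W^s(x)$ contains $p$ disjoint arcs of length at least $\delta$ on each side of $z$. Since $p\delta>B$, this is a contradiction.

Finally, an open arc of a maximal curve which has infinite length in both directions is the whole curve.
\end{proof}

\subsection{Proof of Theorem D}

An ergodic stationary measure with an atom is uniform on a finite orbit, hence invariant. So $\nu$ has no atoms, and distinct maximal curves meet in null sets.

\medskip\noindent{\bf Case 1: some maximal curve has positive mass.} The largest such mass is attained, by finitely many curves. Let $\ml L$ be the set of these curves. The identity $\nu(\ell)=\sum_f\mu(f)\nu(f^{-1}\ell)$ shows that $f^{-1}\ml L\subset\ml L$ for $f\in\ml S$. As $\ml L$ is finite, it is $\G$-invariant. By ergodicity its union has full measure and $\G$ acts transitively on it. This is (a).

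\medskip\noindent{\bf Case 2: every maximal curve is null.} By Proposition \ref{germs} and Lemma \ref{complete}, there is a Borel set $Z$ of full measure such that, for $z\in Z$, the stable manifold of $z$ equals $\ell(z)$ for almost every future. Let $\ml L_0=\{\ell(z):z\in Z\}$. Any two members of $\ml L_0$ are stable manifolds for a common future. They are therefore injectively immersed lines, and they are equal or disjoint.

Call a family $\ml F$ of maximal curves \emph{full} if $\ell(z)\in\ml F$ for $\nu$-a.e.\ $z$. Let $\ml F$ be full and let $f\in\ml S$. The family $f^{-1}\ml F$ is full, because $f_*\nu\ll\nu$ and $\ell(fz)=f\ell(z)$.

We claim that $f\ml F$ is also full. Choose a Borel set $Z'\subset Z$ of full measure on which $\ell(z)\in\ml F$, and put
$$ A=\{z\in Z:\ \ell(z)=f\ell(z')\text{ for some }z'\in Z'\}. $$
This set is the projection of a Borel set, so it is $\nu$-measurable. It satisfies the hypothesis of Lemma \ref{saturated}, since membership in $A$ depends only on $\ell(z)$. Moreover $fz'\in A$ for $\nu$-a.e.\ $z'$, so $f_*\nu(A)=1$. The lemma gives $\nu(A)=1$, which proves the claim.

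It follows that $\gamma\ml L_0$ is full for every $\gamma\in\G$. Since $\G$ is countable, $\ml L=\bigcap_{\gamma\in\G}\gamma\ml L_0$ is full. It is $\G$-invariant and contained in $\ml L_0$. This is (b).

\medskip
Assume from now on that $\mu$ is symmetric and that $\G$ preserves $m$.

\medskip\noindent{\bf Case 2 does not occur.} For $x=(\og,z)$, the word $\eta=(\og_{-1}^{-1},\og_{-2}^{-1},\dots)$ has law $\mu^\N$. By Fubini's theorem we can choose $x$ in some $\Ld_j$ such that, for $\nu$-a.e.\ $y$, the curve $\ell(y)$ is the stable manifold of $y$ for the future $\eta$. For a set of $y$ of positive measure, $\ell(y)$ contains an s-curve of $R_j$. Hence one of these stable manifolds crosses $\beta(x)\subset W^u(x)$ transversally. At the crossing point, $Df^n_\eta$ contracts two independent vectors exponentially. This contradicts the invariance of $m$.

\medskip\noindent{\bf In Case 1 the curves are circles.} Otherwise they are all lines. We use an argument in the spirit of \cite{DKNP}. Let $Y$ be the disjoint union of these lines, each taken twice, once with each orientation. The group $\G$ acts on $Y$ preserving orientation. Lift $\nu$ to $Y$, giving equal weights to the two orientations. The lift $\bar\nu$ is stationary and has no atoms.

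For $y\in Y$, let $\phi(y)$ be the $\bar\nu$-mass of the half-line that precedes $y$. Then $\phi(fy)$ is the mass of the same half-line for $f^{-1}_*\bar\nu$. Symmetry and stationarity give $\sum_f\mu(f)\phi(fy)=\phi(y)$. Using stationarity once more,
$$ \sum_f\mu(f)\int(\phi\circ f-\phi)^2\,d\bar\nu=\int\phi^2\,d\bar\nu-2\int\phi^2\,d\bar\nu+\int\phi^2\,d\bar\nu=0. $$
So for $f\in\ml S$, the equivalent non-atomic measures $f^{-1}_*\bar\nu$ and $\bar\nu$ have the same distribution function on their common support. They are therefore equal, and $\nu$ is invariant, contrary to our assumption. \qed

\section{A general criterion for uniform expansion}\label{criterion}

In this section $\G$ is as in Theorem C, and all measures on $\G$ are finitely supported.

\subsection{The symmetric case}

We use the invariance principle in the following form \cite{Cr, AV}. \emph{For a finitely supported measure on the smooth diffeomorphisms of a closed manifold, an ergodic stationary measure with no negative Lyapunov exponent is invariant under every map in the support.}

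\begin{lemma}\label{reduction}
Suppose that $\G$ preserves no probability measure on $\PTM$, and that $\mu$ generates $\G$ and is not uniformly expanding. Then there is a measure $\nu$ satisfying the assumptions of Theorem D.
\end{lemma}

\begin{proof}
By \cite[Lem.~3.18]{C}, there is an ergodic stationary measure $\hnu$ on $\PTM$ such that
$$ \iint\log\frac{\|D_zf(v)\|}{\|v\|}\,d\mu(f)\,d\hnu(z,[v])\le0. $$
Its projection $\nu$ to $M$ is ergodic and stationary, with exponents $\pm\lambda$ for some $\lambda\geq0$.

If $\lambda=0$, then all three exponents of $\hnu$ on the manifold $\PTM$ vanish, so $\hnu$ is invariant. This is excluded, and so $\lambda>0$. By the ergodic theorem, $\hnu$-almost every line has non-positive growth rate for almost every future, and therefore equals the stable direction. Thus the stable direction is a non-random field $E$. If $\nu$ were invariant, its image under $z\mapsto(z,E(z))$ would be an invariant measure on $\PTM$. Hence $\nu$ is not invariant.
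\end{proof}

\begin{proposition}\label{symmetric}
Assume (iii). Then every symmetric measure generating a subgroup of finite index in $\G$ is uniformly expanding.
\end{proposition}

\begin{proof}
Condition (iii) passes to subgroups of finite index, since we may average an invariant measure, or take the union of invariant circles, over the cosets. If the measure were not uniformly expanding, Lemma \ref{reduction} and the last assertion of Theorem D would produce an invariant finite union of analytic circles.
\end{proof}

\subsection{Invariant families of curves}

We now show that under (iii), the group cannot preserve either kind of family in Theorem D.

\begin{lemma}\label{noline}
Assume (iii). Then $\G$ preserves no non-empty finite family of maximal curves.
\end{lemma}

\begin{proof}
By (iii), such a family consists of lines. Let $\ell$ be one of them, and let $\G_0$ be the subgroup of finite index that preserves $\ell$ and its orientation. A point of $\ell$ fixed by $\G_0$ would give a fixed point in $\PTM$, so there is none. Let $\mu_0$ be a symmetric measure generating $\G_0$.

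We use the recurrence theorem of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}. \emph{For a symmetric finitely supported measure on $\mathrm{Homeo}_+(\R)$ with no global fixed point, there is a compact interval that the walk almost surely visits infinitely often, from every starting point.} Let $K\subset\ell$ be such an interval for $\mu_0$.

By Proposition \ref{symmetric}, $\mu_0$ is uniformly expanding. The martingale law of large numbers then gives $c>0$ such that, for each unit tangent vector $v$, almost surely $\|Df^n_\og(v)\|\geq e^{cn}$ for all large $n$ (see the proof of \cite[Prop.~2.2]{C}). So for every $y\in\ell$, almost surely $y$ belongs to infinitely many of the sets
$$ B_n(\og)=\{y\in\ell:\ f^n_\og y\in K,\ \|D_yf^n_\og|_{T\ell}\|\geq e^{cn}\}. $$
On the other hand, $B_n(\og)$ has length at most $e^{-cn}\,\mathrm{length}(K)$. By the Borel--Cantelli lemma, for each $\og$, almost every $y$ belongs to only finitely many of these sets. This contradicts Fubini's theorem.
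\end{proof}

\begin{lemma}\label{crossing}
Assume (iii), and let $\ml L$ be a non-empty $\G$-invariant family of maximal curves. Then two arcs lying on members of $\ml L$ cross transversally.
\end{lemma}

\begin{proof}
Let $\mu_0$ be a symmetric measure generating $\G$. It is uniformly expanding by Proposition \ref{symmetric}. By (R1), $m$ is ergodic and has one positive and one negative exponent. We apply Section \ref{prelim} to $\mu_0$ and $m$, for which $\tnu=\mu_0^\Z\times m$.

The stable direction of a uniformly expanding walk is not non-random \cite[Lem.~3.3]{C}. The backward walk also has law $\mu_0$, so $E^u(x)$ is not a function of $z$ alone. If $\tnu(\Ld)$ is close enough to $1$, we can therefore choose typical points $x,x'\in\Ld$ over the same $z\in M$ with $E^u(x)\neq E^u(x')$. The curves $\beta(x)$ and $\beta(x')$ cross transversally at $z$. It suffices to show that each of them is a $C^1$ limit of arcs lying on members of $\ml L$.

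By \cite[Lem.~3.7, Lem.~3.8]{C}, there are $\theta,r>0$ with the following property. For each unit tangent vector $(y,v)$, with probability at least $0.98$ the stable manifold of $y$ makes an angle greater than $\theta$ with $v$, and contains an arc of radius $r$ about $y$ whose direction varies by less than $\theta/100$. Let $\xi$ be an arc on a member of $\ml L$. Apply this to all $y$ near an interior point of $\xi$, with $v$ nearly tangent to $\xi$. We find a set of positive $\tnu$-measure of points whose stable manifolds cross $\xi$ transversally.

By (P5), there are $\gamma\in\G$ and $j$ such that $\gamma\xi$ contains a u-curve $\xi'$ of $R_j$. By ergodicity, $T^{-n}x\in\Ld_j$ for infinitely many $n$. By (P4), the image of $\xi'$ under $\og_{-1}\circ\cdots\circ\og_{-n}$ then contains a u-curve, and these u-curves converge to $\beta(x)$ in the $C^1$ topology. They lie on members of $\ml L$, because $\ml L$ is $\G$-invariant. The same argument applies to $x'$.
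\end{proof}

\subsection{Proof of Theorem C}

The implication (i)$\Rightarrow$(ii) is clear.

Assume (ii), and let $\mu$ be symmetric and uniformly expanding. If $\G$ preserved a probability measure $\hnu$ on $\PTM$, then $f\mapsto\int\log(\|Df(v)\|/\|v\|)\,d\hnu$ would be a homomorphism from $\G$ to $\R$. Its $\mu^{(N)}$-average would vanish by symmetry, contradicting uniform expansion. If $\G$ preserved a finite union of analytic circles, then each $f\in\G$ would preserve their total length. By Jensen's inequality, the average of $\log\|Df(v)\|$ over their unit tangent vectors would be at most $0$, again a contradiction. This proves (iii).

Assume (iii), and suppose that some $\mu$ generating $\G$ is not uniformly expanding. Lemma \ref{reduction} and Theorem D give a $\G$-invariant family $\ml L$. Alternative (a) contradicts Lemma \ref{noline}, and alternative (b) contradicts Lemma \ref{crossing}. This proves (i). \qed

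\section{Discrete random perturbation of the standard map}\label{smap}

\subsection{Shears}

In both applications we check (iii) with twist maps, following a familiar pattern \cite{G, CD2}. Suppose that $g\in\G$ preserves an open set with coordinates $(a,\psi)$, where $a$ ranges over an interval or a circle and $\psi\in\R/2\pi\Z$, and that
$$ g(a,\psi)=(a,\psi+\theta(a)). $$
We say that $g$ \emph{shears} a tangent line at $(a,\psi)$ if $\theta'(a)\neq0$ and $da$ does not vanish on the line.

\begin{lemma}\label{shear}
If every tangent line to $M$ is sheared by some element of $\G$, then (iii) holds.
\end{lemma}

\begin{proof}
We have $Dg^n(v_a,v_\psi)=(v_a,v_\psi+n\theta'(a)v_a)$. So a sheared line is not recurrent under $g$, and its nonzero vectors grow without bound. By Poincar\'e recurrence, the open set of lines sheared by $g$ is null for every $g$-invariant probability measure. Countably many such sets cover $\PTM$, so there is no invariant probability measure.

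Any analytic circle contains an arc whose tangent lines are all sheared by one element $g$. The lengths of the images of this arc under $g^n$ tend to infinity. This is impossible if $g$ permutes a finite set of circles containing the given one.
\end{proof}

\subsection{Proof of Theorem A}

Let $\G$ be the group generated by the $F_b$ with $b\in\Omega$. Write $S_c(x,y)=(x+c,y)$ and $\Delta_c(t)=V(t+c)-V(t)$. Since $F_b^{-1}F_{b'}=S_{b'-b}$, we have $S_c\in\G$ for all $c\in H$. Fix $b\in\Omega$. From $F^{-1}(x,y)=(y,V(y)-x)$ we compute
$$ F_b^{-1}S_cF_b(x,y)=(x,\,y-c),\qquad F_bS_cF_b^{-1}(x,y)=(x+\Delta_c(y),\,y+c). $$
Hence for every $c\in H$, the group $\G$ contains the maps
$$ h_c(x,y)=(x+\Delta_c(y),\,y),\qquad F_b^{-1}h_cF_b(x,y)=(x,\,y-\Delta_c(x+b)). $$
By assumption, for every $t$ there is $c\in H$ with $\Delta_c'(t)\neq0$. So every non-horizontal line is sheared by a map of the first kind, and every non-vertical line by a map of the second kind. Lemma \ref{shear} and Theorem C give uniform expansion.

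Now let $V(x)=L\sin x+2x$ with $L\neq0$. The function $V'$ takes each value at most twice on the circle, so the assumption holds when $|H|\geq3$.

Suppose that the semigroup has a finite orbit, and let $(x,y)$ be one of its points. This orbit is $\G$-invariant, so $H$ has finite order $q\ge3$, and $\Delta_c(y)\in\pi\Q$ for all $c\in H$. Put $s_j=L\sin(y+2\pi j/q)$. The differences of the $s_j$ lie in $\pi\Q$, and their sum over a period is zero. So each $s_j$ lies in $\pi\Q$. They are not all zero, and
$$ s_{j+1}+s_{j-1}=2\cos(2\pi/q)\,s_j. $$
Thus $\cos(2\pi/q)$ is rational, which forces $q\in\{3,4,6\}$. In all other cases there is no finite orbit, and the last assertion follows from (R1) and (R2). \qed

\subsection{A smooth counterexample}

\begin{proposition}\label{smooth}
There are two area-preserving $C^\infty$ diffeomorphisms of $\T^2$ whose group satisfies (iii), and whose semigroup has an orbit that is infinite and not dense. In particular, no measure supported on them is uniformly expanding.
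\end{proposition}

\begin{proof}
Let $\Omega=\{0,1\}$. Choose a $C^\infty$ function $V$ with $V(x+2\pi)=V(x)+4\pi$ and
$$ V(x)=\frac x3+3(x-b)\qquad\text{for }x\in[b,b+\tfrac12],\ b\in\Omega. $$
The group $H$ is dense in the circle and $V'$ is not constant, so $V'$ is non-constant on every coset of $H$. The verification of (iii) above did not use analyticity of $V$, so (iii) holds for the group generated by $F_0$ and $F_1$.

The map $F$ conjugates $F_b$ to $g_b(x,y)=(V(x)+b-y,\,x)$. Let
$$ K=\{(y/3+b,\ y):\ y\in[0,\tfrac32],\ b\in\Omega\}. $$
For $(x,y)\in K$ we have $x\in[0,\frac32]$ and $V(x)-y=x/3$. So $g_b(x,y)=(x/3+b,\,x)\in K$. The semigroup orbit of the origin is therefore infinite and contained in the union $K$ of two segments. The last assertion follows from (R2).
\end{proof}

\section{Outer automorphism group action on character variety}\label{cvariety}

We use the trace coordinates of \cite[Sect.~8.2]{C}. For $s\in(-2,2)$,
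$$ \mathfrak X_s=\{(x,y,z)\in[-2,2]^3:\ x^2+y^2+z^2-xyz-2=s\} $$
is a real-analytic sphere on which $|x|,|y|,|z|<2$. The group $\Out(F_2)$ acts on it by polynomial maps preserving a smooth measure \cite{G}. It contains the Dehn twist
$$ \tau_X(x,y,z)=(x,\,z,\,xz-y) $$
and an element that permutes the three coordinates cyclically.

\begin{proof}[Proof of Theorem B]
The level sets of $x$ are the ellipses $y^2+z^2-xyz=s+2-x^2$. They degenerate only at the two points where $y=z=0$, and there $dx$ vanishes on $T\mathfrak X_s$. On each ellipse, $\tau_X$ acts by a linear map of determinant $1$ and trace $x$. Away from those two points there are therefore coordinates $(x,\psi)$ in which
$$ \tau_X(x,\psi)=(x,\ \psi+\arccos(x/2)). $$
So every nonzero power of $\tau_X$ shears every tangent line on which $dx\neq0$. Conjugating by the cyclic permutation gives twists with the same property for $dy$ and $dz$.

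A subgroup of finite index contains a nonzero power of each of these three twists. On every tangent line, at least one of $dx$, $dy$, $dz$ is nonzero. Lemma \ref{shear} and Theorem C finish the proof.
\end{proof}

It remains to check that Theorem B covers the generators used in \cite{C}. Identify $\Out(F_2)$ with $\mathrm{GL}(2,\Z)$, so that the twists $\tau_X$ and $\tau_Y$ of \cite{C} become
$$ U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad W=\begin{pmatrix}1&0\\1&1\end{pmatrix}. $$
Three of the sixteen generators are $f_2=U^3W^2$, $f_3=U^2W^3$ and $f_4=UW^4$. With $c=UW^{-1}$ we have
$$ f_2f_3^{-1}=U^2cU^{-2},\qquad f_3f_4^{-1}=UcU^{-1}. $$
In $\mathrm{PSL}(2,\Z)$, the elements $c$ and $U^{-1}cU$ are rotations of order three about $e^{i\pi/3}$ and $e^{2i\pi/3}$, and they generate the subgroup of index two. So $f_2,f_3,f_4$ generate a subgroup of finite index. Hence (R1) and (R2) hold on every $\mathfrak X_s$, both for the sixteen generators and for these three alone.

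\begin{thebibliography}{BFLM}
\bibitem[AV]{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).
\bibitem[BLS]{BLS} E. Bedford, M. Lyubich, J. Smillie, \emph{Polynomial diffeomorphisms of $\mathbb C^2$. IV}, Invent. Math. 112 (1993).
\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem[BXY]{BXY} A. Blumenthal, J. Xue, L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).
\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
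\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
\bibitem[BR]{BR} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem[CD1]{CD1} S. Cantat, R. Dujardin, \emph{Random dynamics on real and complex projective surfaces}, J. Reine Angew. Math. 802 (2023).
\bibitem[CD2]{CD2} S. Cantat, R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, arXiv:2211.02418.
\bibitem[CDM]{CDM} S. Cantat, C. Dupont, F. Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, arXiv:2404.01721.
\bibitem[C]{C} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.
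\bibitem[Cr]{Cr} H. Crauel, \emph{Non-Markovian invariant measures are hyperbolic}, Stochastic Process. Appl. 45 (1993).
\bibitem[DKNP]{DKNP} B. Deroin, V. Kleptsyn, A. Navas, K. Parwani, \emph{Symmetric random walks on $\mathrm{Homeo}^+(\R)$}, Ann. Probab. 41 (2013).
\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, arXiv:2410.08445.
\bibitem[F]{F} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).
\bibitem[G]{G} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).
\bibitem[KM]{KM} A. Katok, L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok, B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge Univ. Press, 1995.
\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms. I}, Ann. of Math. 122 (1985).
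\bibitem[LQ]{LQ} P.-D. Liu, M. Qian, \emph{Smooth Ergodic Theory of Random Dynamical Systems}, Lecture Notes in Math. 1606, Springer, 1995.
\bibitem[LS]{LS} Z. Liu, Y. Shi, \emph{Quantitative exponential mixing for the randomized Chirikov standard map}, arXiv:2605.20702.
\bibitem[M]{M} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem[N]{N} A. Nerri\`ere, \emph{Random dynamics of plane polynomial automorphisms}, arXiv:2605.02459.
\bibitem[RS]{RS} V. A. Rokhlin, Ya. G. Sinai, \emph{Construction and properties of invariant measurable partitions}, Dokl. Akad. Nauk SSSR 141 (1961).
\end{thebibliography}

\end{document}
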